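\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{cite}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Gradient regularity for planar power-law flows]{Gradient regularity for unsteady power-law flows in two space dimensions via a scale-invariant oscillation estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The strain rate of a two-dimensional periodic flow of an incompressible power-law fluid is shown to be bounded and continuous at positive times. This holds for every exponent $p>1$ and data of any size, including when the viscosity vanishes or is infinite at zero shear. For $p\ge 2$, the full velocity gradient is H\"older continuous. For the non-degenerate Carreau law, smooth solutions are global for every $p>1$.
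\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The velocity $u$ and pressure $\pi$ of a planar incompressible fluid with shear-dependent viscosity solve
\begin{subequations}\label{pl}
\begin{align}
\partial_t u+(u\cdot\nabla)u+\nabla\pi&=\dv S(Du)+f \;\text{ in }\;(0,\infty)\times\T^2\,,\label{pla}\\
\dv u&=0\;\text{ in }\;(0,\infty)\times\T^2\,,
\end{align}
where $\T^2:=\R^2/\mathbb{Z}^2$, together with the initial condition
\begin{equation}
u(0)=u^{in}\;\text{ in }\;\T^2\,.
\end{equation}
\end{subequations}
Here $Du:=(\nabla u+\nabla u^\top)/2$ is the strain rate. The stress $S$ and its companion $V$ are given by
\begin{equation*}
S(A):=(\kappa^2+|A|^2)^{(p-2)/2}A\,,\qquad V(A):=(\kappa^2+|A|^2)^{(p-2)/4}A\,,
\end{equation*}
with $p\in(1,\infty)$ and $\kappa\in[0,1]$. The choice $\kappa>0$ gives the Carreau law. The choice $\kappa=0$ gives the Ostwald--de Waele power law, of which Smagorinsky's model is the case $p=3$. Throughout, $u^{in}$ is divergence free, $f\in C^\infty([0,\infty)\times\T^2,\R^2)$, and both have zero spatial mean.

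The analysis of \eqref{pl} goes back to Ladyzhenskaya \cite{La1967}. On $\T^2$, both the kinetic energy and the enstrophy are Liapunov functionals when $f=0$, and the corresponding estimates lead to the class
\begin{equation}\label{strong}
u\in C([0,T],L_2)\cap L_\infty((0,T),H^1)\,,\qquad V(Du)\in L_2((0,T),H^1)\,,\qquad T>0\,,
\end{equation}
see \cite{MNRR1996}. We call a distributional solution satisfying \eqref{strong} a \emph{strong solution}. To go beyond \eqref{strong}, one first has to bound $Du$. For the parabolic $p$-Laplace system, the gradient is bounded and H\"older continuous \cite{DF1985}, and the proof exploits that its modulus is a subsolution to a scalar equation. The symmetric gradient and the pressure in \eqref{pla} both destroy this property.

In two space dimensions, Ne\v{c}as and \v{S}ver\'ak \cite{NS1991} found a substitute for uniformly parabolic systems. They prove higher integrability of $\partial_tu$ from the linearized equation and then use elliptic theory at each time. This method was carried over to fluids by Seregin \cite{Se1998} and by Kaplick\'y, M\'alek, and Star\'a \cite{KMS2002}. The latter work is the closest to ours. It provides periodic solutions with H\"older continuous gradient under the assumptions $\kappa>0$ and $p>4/3$. Further results for non-degenerate laws can be found in \cite{Ka2005} for no-slip boundary conditions and in \cite{BK2016} for the system without pressure. For $\kappa=0$, H\"older continuity of the gradient of \emph{steady} planar Stokes flows is proved in \cite{DKS2014}.

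When $\kappa=0$, the linearized equation is no longer uniformly parabolic, even if $Du$ is bounded. To our knowledge, boundedness of $Du$ for unsteady flows has remained open in this case, as well as for $\kappa>0$ and $p\le4/3$. Our first result settles this question for all values of the parameters.

\begin{theorem}\label{Th1}
Let $p\in(1,\infty)$, $\kappa\in[0,1]$, and $u^{in}\in H^1(\T^2,\R^2)$. Then \eqref{pl} has a unique strong solution $u$. Given $0<\tau<T$, there is $C>0$, depending only on $p$, $\tau$, $T$, $f$, and $\|u^{in}\|_{H^1}$, such that the following holds.
\begin{itemize}
\item[(r1)] The strain rate $Du$ is continuous on $(0,\infty)\times\T^2$ and
\begin{equation*}
\|Du(t)\|_\infty\le C\,,\qquad t\in[\tau,T]\,.
\end{equation*}
\item[(r2)] The gradient $\nabla u$ is locally H\"older continuous on the open subset of $(0,\infty)\times\T^2$ where $\kappa+|Du|>0$.
\item[(r3)] If $p\ge2$, then there is $\alpha\in(0,1)$, depending only on $p$, with
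\begin{equation*}
\|\nabla u\|_{C^\alpha([\tau,T]\times\T^2)}\le C\,.
\end{equation*}
\end{itemize}
\end{theorem}

One case is not fully resolved. For $\kappa=0$ and $p<2$, we prove that $Du$ is continuous across its zero set, but we do not obtain H\"older continuity there.

For the Carreau law, the restriction $p>4/3$ can be dropped altogether.

\begin{theorem}\label{Th2}
Let $p\in(1,\infty)$, $\kappa\in(0,1]$, and $u^{in}\in C^\infty(\T^2,\R^2)$. Then \eqref{pl} has a solution $u\in C^\infty([0,\infty)\times\T^2,\R^2)$.
\end{theorem}

The proofs start from a third functional, $\|\partial_tu\|_2^2$, whose dissipation controls
\begin{equation}\label{diss}
\iint|\partial_tV(Du)|^2\ \rd x\rd t\,.
\end{equation}
In the plane, \eqref{diss} is invariant under parabolic dilations, and it is multiplied by $\lambda^{2-2p}$ when the strain rate is divided by $\lambda$. After normalization, it is therefore small wherever $Du$ is close to a large maximum. A Liouville theorem for steady flows then shows that $Du$ is nearly constant in the mean, on every scale. This alone does not prevent its averages from drifting over many scales. Such a drift is ruled out by a decay estimate which applies as soon as the averages move away from zero. No higher integrability of $\partial_tu$ is needed.

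Several known ideas enter this scheme. The decay estimate is a linearization argument in the spirit of the $A$-caloric approximation \cite{DM2005}. Our way of discarding the pressure is a variant of the local pressure decomposition of \cite{Wo2007}. The proof of (r3) uses the intrinsic scaling and the alternative of \cite{DF1985}.

Section~\ref{sec2} contains the local oscillation estimate on which everything else rests. Two tools used there, the Liouville theorem and a Caccioppoli inequality, are proved in appendices~\ref{appA} and~\ref{appB}. In section~\ref{sec3} we bound $Du$ independently of $\kappa>0$ and prove Theorem~\ref{Th2}. A H\"older estimate independent of $\kappa$ is derived for $p\ge2$ in section~\ref{sec4}, and Theorem~\ref{Th1} follows in section~\ref{sec5}.

\bigskip

\paragraph{\textbf{Notation.}} We write $\|\cdot\|_q$ for the norm in $L_q(\T^2)$ and $\mathbf{S}$ for the space of symmetric trace-free $2\times2$ matrices. We set $Q_r(t,x):=(t-r^2,t]\times B_r(x)$ and omit the center when it is the origin. The relation $\simeq$ means comparability with constants depending only on $p$. It is classical, see \cite{DE2008}, that
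\begin{equation}\label{alg}
\begin{split}
(S(A)-S(B)):(A-B)&\simeq|V(A)-V(B)|^2\simeq(\kappa+|A|+|B|)^{p-2}|A-B|^2\,,\\
|S(A)-S(B)|&\simeq(\kappa+|A|+|B|)^{p-2}|A-B|\,.
\end{split}
\end{equation}
We also use the versions of \eqref{alg} for derivatives, obtained by letting $B\to A$. For $|A|,|B|\le1$, \eqref{alg} gives
\begin{equation}\label{alg2}
|A-B|^{\max\{2,p\}}\le C|V(A)-V(B)|^2\,,\qquad|S(A)-S(B)|\le C|A-B|^{\min\{1,p-1\}}\,.
\end{equation}
The convex potential of $S$ vanishing at zero is denoted by $\Phi$. It satisfies $0\le\Phi\le|V|^2$.

For a scalar function $\psi$, we put $\nabla^\perp\psi:=(-\partial_2\psi,\partial_1\psi)$ and $\cD\psi:=D\nabla^\perp\psi$. The operator $\cD$ maps the space $\mathcal{P}$ of polynomials of degree at most two onto $\mathbf{S}$, and its kernel is $\mathcal{N}:=\mathrm{span}\{1,x_1,x_2,|x|^2\}$. On a disc or an annulus $U$, the inequalities of Korn and Poincar\'e give
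\begin{equation}\label{korn}
\inf_{\nu\in\mathcal{N}}\|\psi-\nu\|_{H^2(U)}\le C(U)\|\cD\psi\|_{L_2(U)}\,.
\end{equation}
On $\T^2$ we use Korn's inequality $\|\nabla u\|_q\le C(q)\|Du\|_q$, $1<q<\infty$. Finally, for a cylinder $Q=I\times B$, we set $[g]_Q:=\|g\|_{L_\infty(I,L_4(B))}$.

\section{A local oscillation estimate}\label{sec2}

In this section, $p\in(1,\infty)$, $\kappa\in[0,1]$, and no constant depends on $\kappa$. We work with the stream function and regard the convective term as part of a force $g$. A \emph{local solution} on $Q=I\times B$ is a function $\psi\in C(\bar I,H^2(B))\cap H^1(I,H^1(B))$ such that $G:=\cD\psi$ is bounded, $\partial_tV(G)\in L_2(Q)$, and, for a.a. $t\in I$,
\begin{equation}\label{weak}
\int_B\left[\nabla\partial_t\psi\cdot\nabla\varphi+S(G):\cD\varphi\right]\ \rd x=\int_Bg\cdot\nabla^\perp\varphi\ \rd x\,,\qquad\varphi\in H_0^2(B)\,.
\end{equation}
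Its \emph{$(r,\lambda)$-rescaling} at $(t_0,x_0)$ is
\begin{equation}\label{scal}
\tilde\psi(t,x):=\frac{1}{r^2\lambda}\psi\big(t_0+r^2\lambda^{2-p}t,x_0+rx\big)\,.
\end{equation}
This is a local solution with parameter $\kappa/\lambda$, strain rate $\tilde G=G/\lambda$, and force $\tilde g=r\lambda^{1-p}g$. On corresponding cylinders,
\begin{equation}\label{scal2}
\|\partial_tV(\tilde G)\|_{L_2(\tilde Q)}=\lambda^{1-p}\|\partial_tV(G)\|_{L_2(Q)}\,,\qquad[\tilde g]_{\tilde Q}=r^{1/2}\lambda^{1-p}[g]_Q\,.
\end{equation}

Let $P_r(t)$ be the orthogonal projection of $\psi(t)$ onto $\mathcal{P}$ in $L_2(B_r)$, and define
\begin{equation*}
A_r(t):=\cD P_r(t)\,,\qquad\cE(r):=\sup_{-r^2<t\le0}r^{-3}\|\psi(t)-P_r(t)\|_{L_2(B_r)}\,.
\end{equation*}
Since $\cD\mathcal{P}=\mathbf{S}$, it follows from \eqref{korn} that, for every $A\in\mathbf{S}$,
\begin{equation}\label{proj}
|A_r(t)-A|+r^{-3}\|\psi(t)-P_r(t)\|_{L_2(B_r)}\le Cr^{-1}\|G(t)-A\|_{L_2(B_r)}\,.
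\end{equation}

\begin{proposition}\label{P1}
Given $\beta\in(0,1)$, there are $\delta,\alpha\in(0,1)$, $R\ge2$, and $C>0$, depending only on $p$ and $\beta$, with the following property. Let $\psi$ be a local solution on $Q_R$ with
\begin{equation*}
|G|\le1\,,\qquad\|\partial_tV(G)\|_{L_2(Q_R)}+[g]_{Q_R}\le\delta\,.
\end{equation*}
\begin{itemize}
\item[(a)] There is $A_*\in\mathbf{S}$ such that $|G-A_*|\le\beta/2$ a.e. in $Q_1$.
\item[(b)] If $\kappa+\|G\|_{L_\infty(Q_1)}\ge2\beta$, then $\cE(r)\le Cr^\alpha$ for $r\in(0,1]$.
\end{itemize}
\end{proposition}

\subsection{Almost steady solutions}

We first show that a slowly varying strain rate is close to a constant. Only an $L_1$-norm is assumed to be small here, which will matter in section~\ref{sec4}.

\begin{lemma}\label{Lflat}
Given $\varepsilon>0$, there are $\delta_\varepsilon>0$ and $R_\varepsilon\ge1$, depending only on $p$ and $\varepsilon$, such that the following holds. If $\psi$ is a local solution on $Q_{R_\varepsilon}$ with
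\begin{equation*}
|G|\le1\,,\qquad\|\partial_tV(G)\|_{L_1(Q_{R_\varepsilon})}+[g]_{Q_{R_\varepsilon}}\le\delta_\varepsilon\,,
\end{equation*}
then there is $A\in\mathbf{S}$ with $|A|\le1$ and $\|G(t)-A\|_{L_2(B_1)}\le\varepsilon$ for all $t\in[-1,0]$.
\end{lemma}

\begin{proof}
Otherwise, for each $k\ge1$, there is a local solution $\psi_k$ on $Q_k$ which satisfies the assumptions with $1/k$ in place of $\delta_\varepsilon$ and violates the conclusion. We may assume that the parameters $\kappa_k$ converge to some $\kappa$. The corresponding stresses $S_k$ then converge locally uniformly to $S$. Integrating $\partial_tV(G_k)$ in time and using \eqref{alg2}, we find, for every $\rho\ge1$,
\begin{equation}\label{f1}
\sup_{-1\le t\le0}\left(\|G_k(t)-G_k(0)\|_{L_2(B_\rho)}+\|S_k(G_k(t))-S_k(G_k(0))\|_{L_2(B_\rho)}\right)\longrightarrow0\,.
\end{equation}
Set $z_k:=\psi_k(0)-\psi_k(-1)$. Integration of \eqref{weak} over $(-1,0)$ gives, for fixed $\rho$,
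\begin{equation}\label{f2}
\int S_k(G_k(0)):\cD\varphi\ \rd x=\int\varphi\,\Delta z_k\ \rd x+o(1)\|\varphi\|_{H^2}\,,\qquad\varphi\in H_0^2(B_\rho)\,.
\end{equation}
Let $b_k$ be the mean of $\Delta z_k$ over $B_1$. By \eqref{korn} and \eqref{f1}, $\Delta z_k-b_k\to0$ in $L_2(B_\rho)$. In \eqref{f2} we take $\varphi=\chi(\cdot/\rho)$, where $\chi\in C_c^\infty(B_1)$ has integral one. As $S_k(G_k)$ is bounded, this gives $\limsup|b_k|\le C\rho^{-2}$. Since $\rho$ is arbitrary, $b_k\to0$. Thus the whole right-hand side of \eqref{f2} is $o(1)\|\varphi\|_{H^2}$.

By \eqref{korn}, there are $\nu_k\in\mathcal{N}$ such that a subsequence of $\phi_k:=\psi_k(0)-\nu_k$ converges to some $\phi$, weakly in $H^2_{loc}(\R^2)$ and strongly in $H^1_{loc}(\R^2)$. Moreover, $|\cD\phi|\le1$. For $0\le\chi\in C_c^\infty(\R^2)$, the choice $\varphi=\chi(\phi_k-\phi)$ in \eqref{f2} and the weak convergence yield
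\begin{equation*}
\int\chi\,\big(S_k(\cD\phi_k)-S_k(\cD\phi)\big):(\cD\phi_k-\cD\phi)\ \rd x\longrightarrow0\,.
\end{equation*}
Hence $G_k(0)=\cD\phi_k\to\cD\phi$ in $L_{2,loc}(\R^2)$ by \eqref{alg} and \eqref{alg2}. Passing to the limit in \eqref{f2}, we see that Lemma~\ref{LA} applies to $\phi$, so that $\cD\phi$ is constant. Together with \eqref{f1}, this contradicts the choice of $\psi_k$.
\end{proof}

\subsection{Decay away from zero shear}

\begin{lemma}\label{Ldecay}
Given $b\in(0,1)$, there are $\theta,\varepsilon_0\in(0,1)$ and $\Gamma,C\ge1$, depending only on $p$ and $b$, with the following property. Let $\psi$ be a local solution on $Q_1$ with $|G|\le1$, and set $E(r):=\cE(r)+\Gamma r^{1/2}[g]_{Q_1}$. If $E(1)\le\varepsilon_0$ and $\kappa+|A_1|\ge2b$ on $(-1,0]$, then
\begin{equation*}
E(\theta^j)\le2^{-j}E(1)\,,\qquad|A_{\theta^j}(0)-A_1(0)|\le CE(1)\,,\qquad j\ge0\,.
\end{equation*}
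\end{lemma}

\begin{proof}
We first perform one step, assuming only that $\kappa+|A_1|\ge b$ and $e:=\cE(1)+[g]_{Q_1}\le1$. Put
\begin{equation*}
\phi:=\psi-P_1\,,\qquad\Sigma:=S(G)-S(A_1)\,,\qquad\mathcal{A}(t):=S'(A_1(t))\,,\qquad\mathcal{R}:=\Sigma-\mathcal{A}\cD\phi\,.
\end{equation*}
By \eqref{proj}, $|A_1|\le C$. Hence \eqref{alg} provides $\Lambda=\Lambda(p,b)$ such that the symmetric map $\mathcal{A}$ has its eigenvalues in $[\Lambda^{-1},\Lambda]$ and
\begin{equation}\label{d1}
|\Sigma|\le\Lambda|\cD\phi|\,,\qquad\Sigma:\cD\phi\ge\Lambda^{-1}|\cD\phi|^2\,,\qquad|\mathcal{R}|\le\Lambda\min\{|\cD\phi|,|\cD\phi|^2\}\,.
\end{equation}
The quadratic bound on $\mathcal{R}$ follows from Taylor's formula where $|\cD\phi|\le b/2$, and from the linear bound elsewhere. Since $\Delta P_1$ and $A_1$ do not depend on $x$, the function $\phi$ solves \eqref{B2}. Lemma~\ref{LB2} and \eqref{d1} then give
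\begin{equation}\label{d2}
\|\mathcal{R}\|_{L_2(Q_{1/2})}\le Ce\,,\qquad\|\mathcal{R}\|_{L_1(Q_{1/2})}\le Ce^2\,.
\end{equation}

We restrict $\mathcal{R}$ and $g$ to $B_{1/2}$ and extend them by zero to the periodic cell $(-1,1)^2$. Let $\zeta$ be the periodic function with zero mean and $\zeta(-1/4)=0$ which solves
\begin{equation*}
\int\left[-\partial_t\zeta\,\Delta\varphi+\mathcal{A}\cD\zeta:\cD\varphi\right]\ \rd x=\int\left[g\cdot\nabla^\perp\varphi-\mathcal{R}:\cD\varphi\right]\ \rd x
\end{equation*}
for all smooth periodic $\varphi$. As $\mathcal{A}$ does not depend on $x$, this is a scalar linear differential equation for each Fourier coefficient. The symbol of $\cD$ is real and has squared norm $|\xi|^4/2$. Hence, for $\xi\ne0$,
\begin{equation*}
|\hat\zeta(t,\xi)|\le C\int_{-1/4}^t\exp\big(-c|\xi|^2(t-s)\big)\left(|\hat{\mathcal{R}}(s,\xi)|+|\hat g(s,\xi)|\right)\ \rd s\,.
\end{equation*}
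In particular, $\nabla^2\zeta$ and $\partial_t\zeta$ are square integrable. The contribution of $\mathcal{R}$ to the right-hand side is bounded both by $C\|\mathcal{R}\|_{L_1}$ and by $C|\xi|^{-1}\|\hat{\mathcal{R}}(\cdot,\xi)\|_{L_2}$. We use the first bound for $|\xi|\le e^{-1/2}$ and the second one otherwise. With \eqref{d2}, this gives
\begin{equation}\label{d3}
\sup_{-1/4<t\le0}\|\zeta(t)\|_{L_2(B_{1/2})}\le C\big(e^{3/2}+[g]_{Q_1}\big)\,.
\end{equation}

Let $y:=\phi-\zeta$. Its spatial mollifications and all their spatial derivatives solve \eqref{B2} on $Q_{1/4}$, with the linear stress given by $\mathcal{A}$ and no force. Five applications of Lemma~\ref{LB2} on shrinking cylinders, together with $H^5\subset C^3$, show that $\|y(t)\|_{C^3(B_{1/128})}\le Ce$ for $-128^{-2}<t\le0$. Taylor's formula and \eqref{d3} now give $C_1=C_1(p,b)\ge1$ with
\begin{equation}\label{d4}
\cE(\theta)\le C_1\theta e+C_1\theta^{-3}\big(e^{3/2}+[g]_{Q_1}\big)\,,\qquad0<\theta\le1/128\,.
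\end{equation}
We fix such a $\theta$ with $C_1\theta\le1/8$, set $\Gamma:=8C_1\theta^{-3}$, and require $\Gamma\varepsilon_0^{1/2}\le1$. Since $\theta^{1/2}\le1/8$ and $e\le E(1)\le\varepsilon_0$, \eqref{d4} implies $E(\theta)\le E(1)/2$.

To iterate, observe that $P_{\theta r}-P_r$ is the projection of $\psi-P_r$ in $L_2(B_{\theta r})$. Therefore $|A_{\theta r}-A_r|\le C_2\cE(r)$ on $(-r^2,0]$, with $C_2$ depending only on $\theta$. We also require $2C_2\varepsilon_0\le b$. If $E(\theta^i)\le2^{-i}E(1)$ for $i\le j$, then $|A_{\theta^j}-A_1|\le2C_2E(1)\le b$ on $(-\theta^{2j},0]$. So \eqref{d4} applies to the $(\theta^j,1)$-rescaling of $\psi$ and gives $E(\theta^{j+1})\le E(\theta^j)/2$. Both assertions follow by induction.
\end{proof}

\subsection{The oscillation estimate}

\begin{proof}[Proof of Proposition~\ref{P1}]
Let $\theta$, $\varepsilon_0$, and $\Gamma$ be given by Lemma~\ref{Ldecay} for $b=\beta/32$. Let $\varepsilon\in(0,1)$, to be fixed below. The constants $C$ in this proof do not depend on $\varepsilon$. We set $R:=2R_\varepsilon$. By \eqref{scal2} and H\"older's inequality, we can choose $\delta\le\varepsilon$ so small that Lemma~\ref{Lflat} applies to the $(2,1)$-rescaling at the origin, and to the $(r,1)$-rescaling at each point of $Q_1$ for each $r\le1$. Let $A_*$ be the matrix provided by the first of these applications.

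Fix $(t_0,x_0)\in Q_1$, center $A_r$ and $E(r)$ at this point, and put $a_j:=A_{\theta^j}(t_0)$. By Lemma~\ref{Lflat} and \eqref{proj},
\begin{equation}\label{o1}
|a_0-A_*|+|a_{j+1}-a_j|+E(\theta^j)+\sup_{t_0-\theta^{2j}<t\le t_0}|A_{\theta^j}(t)-a_j|\le C\varepsilon\,,\qquad j\ge0\,.
\end{equation}
Let $J\in\{0,1,\dots,\infty\}$ be the first index with $\kappa+|a_J|\ge\beta/8$. For $j<J$ we have $|a_j-a_0|\le\beta/4$. If $J$ is finite, then $|a_J-a_0|\le\beta/4+C\varepsilon$ by \eqref{o1}. In this case, for small $\varepsilon$, \eqref{o1} also allows us to apply Lemma~\ref{Ldecay} to the $(\theta^J,1)$-rescaling, so that $|a_j-a_J|\le C\varepsilon$ for $j\ge J$. In all cases, a suitable choice of $\varepsilon=\varepsilon(p,\beta)$ gives
\begin{equation*}
|a_j-A_*|\le\frac\beta4+C\varepsilon\le\frac\beta2\,,\qquad j\ge0\,.
\end{equation*}
By \eqref{proj}, $a_j\to G(t_0,x_0)$ whenever $x_0$ is a Lebesgue point of $G(t_0)$. This proves (a).

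Under the assumption of (b), part (a) gives $\kappa+|A_*|\ge3\beta/2$. Hence $J=0$ at the origin, and Lemma~\ref{Ldecay} yields $\cE(\theta^j)\le2^{-j}$. Since $\cE(r)\le\theta^{-3}\cE(\theta^j)$ for $\theta^{j+1}<r\le\theta^j$, (b) holds with $\theta^\alpha=1/2$.
\end{proof}

\section{Global smooth solutions: $\kappa>0$}\label{sec3}

Let $\kappa\in(0,1]$ and $0<\tau<T$. In Proposition~\ref{P2} and its proof, $C$ denotes constants depending only on $p$, $\tau$, $T$, $f$, and an upper bound for $\|u^{in}\|_{H^1}$, while $c>0$ depends only on $p$. We abbreviate $V(Du)$ to $V$. Since $u$ has zero mean, $u=\nabla^\perp\psi$ for a periodic function $\psi$ with zero mean, and $\psi$ solves \eqref{weak} with $g=f-(u\cdot\nabla)u$.

\begin{proposition}\label{P2}
Let $T'\in(\tau,T]$ and let $u$ be a smooth solution to \eqref{pl} on $[0,T']$. Then
\begin{align}
\sup_{[0,T']}\|u\|_{H^1}^2+\int_0^{T'}\|V\|_{H^1}^2\ \rd t&\le C\,,\label{e1}\\
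\sup_{[\tau,T']}\|\partial_tu\|_2^2+\int_\tau^{T'}\|\partial_tV\|_2^2\ \rd t&\le C\,,\label{e2}\\
\sup_{[\tau,T']}\|Du\|_\infty&\le C\,.\label{e3}
\end{align}
\end{proposition}

\begin{proof}
\noindent\textsl{Energy and enstrophy}. We test \eqref{pla} with $u$ and with $-\Delta u$. The convective term drops out in both cases, in the second one because the flow is planar and periodic. Then \eqref{alg} and Gronwall's lemma give \eqref{e1}.

\medskip

\noindent\textsl{The time derivative}. Set $w:=\partial_tu$. As $|Du|\le C(1+|V|)^{2/p}$, the inequalities of Gagliardo--Nirenberg, Korn, and Sobolev, along with \eqref{e1}, give
\begin{equation*}
\|u\|_\infty^2\le C\|u\|_4\|\nabla u\|_4\le C\big(1+\|V\|_{H^1}^2\big)\,.
\end{equation*}
Testing \eqref{pla} with $w$, we obtain
\begin{equation*}
\frac12\|w\|_2^2+\frac{\rd}{\rd t}\int_{\T^2}\Phi(Du)\ \rd x\le\|f\|_2^2+\|u\|_\infty^2\|\nabla u\|_2^2\le C\big(1+\|V\|_{H^1}^2\big)\,.
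\end{equation*}
By \eqref{e1}, the integral of $\Phi(Du)$ is at most $C$ at some time in $(0,\tau/2)$. Integrating from that time, we find $t_1\in(\tau/2,\tau)$ with $\|w(t_1)\|_2\le C$.

Next, we differentiate \eqref{pla} in time and test with $w$. This gives
\begin{equation}\label{e4}
\frac12\frac{\rd}{\rd t}\|w\|_2^2+cW\le\int_{\T^2}|Du||w|^2\ \rd x+C\|w\|_2\,,
\end{equation}
where
\begin{equation*}
W:=\int_{\T^2}(\kappa+|Du|)^{p-2}|Dw|^2\ \rd x\simeq\|\partial_tV\|_2^2\,.
\end{equation*}
To handle the first term on the right-hand side of \eqref{e4}, we use Strauss' inequality \cite{St1973}. After a partition of unity, it states that $\|z\|_2\le C(\|Dz\|_1+\|z\|_1)$ for Lipschitz vector fields $z$ on $\T^2$. For $L\ge1$, let $\omega:=(|Du|^{1/2}-L^{1/2})_+$, so that $|Du|\le2L+2\omega^2$. On the set $\{|Du|>L\}$, we have $\kappa+|Du|\simeq|Du|$ and
\begin{equation*}
|\nabla\omega|\le C|Du|^{(1-p)/2}|\nabla V|\le C|\nabla V|\,,\qquad\omega^2|Du|^{2-p}\le L^{1-p}|Du|^2\,.
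\end{equation*}
Strauss' inequality for $z=\omega w$, the Cauchy--Schwarz inequality, and \eqref{e1} therefore give
\begin{equation*}
\|\omega w\|_2^2\le CL^{1-p}W+C\big(1+\|\nabla V\|_2^2\big)\|w\|_2^2\,,
\end{equation*}
with $C$ independent of $L$. Since $p>1$, we may fix $L$ so large that \eqref{e4} becomes
\begin{equation*}
\frac{\rd}{\rd t}\|w\|_2^2+cW\le C\big(1+\|\nabla V\|_2^2\big)\big(1+\|w\|_2^2\big)\,.
\end{equation*}
Gronwall's lemma on $[t_1,T']$ and \eqref{e1} now give \eqref{e2}.

\medskip

\noindent\textsl{The strain rate}. We use \eqref{e2} with $\tau/2$ in place of $\tau$. Let $M$ be the maximum of $(t-\tau/2)|Du(t,x)|$ on $[\tau/2,T']\times\T^2$, attained at $(t_0,x_0)$. It suffices to bound $M$, and we may assume $M>0$. Put $\lambda:=2|Du(t_0,x_0)|$. Then $\lambda\ge2M/T$ and
\begin{equation}\label{e5}
|Du|\le\lambda\;\text{ in }\;[t_0-M/\lambda,t_0]\times\T^2\,.
\end{equation}
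Let $\delta$ and $R$ be given by Proposition~\ref{P1} for $\beta=1/4$. By \eqref{e1}, we can fix $\ell\le C$ with $\ell>4\sup_{[0,T']}\|Du\|_2$. We set $r:=\ell/\lambda$ and consider the $(r,\lambda)$-rescaling at $(t_0,x_0)$.

If $M$ is large, then $\lambda\ge1$, $rR\le1/2$, and $(rR)^2\lambda^{2-p}=(\ell R)^2\lambda^{-p}\le M/\lambda$. Thus $|\tilde G|\le1$ on $Q_R$. Choose $q>4$ with $2/q>3/2-p$, and $s<\infty$ with $1/s+1/q=1/4$. On the time interval in \eqref{e5},
\begin{equation*}
\|g\|_4\le\|f\|_4+C\|u\|_s\|Du\|_q\le C\lambda^{1-2/q}\,.
\end{equation*}
By \eqref{scal2} and \eqref{e2},
\begin{equation*}
\|\partial_tV(\tilde G)\|_{L_2(Q_R)}+[\tilde g]_{Q_R}\le C\big(\lambda^{1-p}+\lambda^{3/2-p-2/q}\big)\,,
\end{equation*}
and this is at most $\delta$ once $M$ exceeds some constant $C$. In that case, Proposition~\ref{P1}~(a), the continuity of $\tilde G$, and $|\tilde G(0,0)|=1/2$ imply $|\tilde G|\ge1/4$ on $Q_1$. Hence $\|Du(t_0)\|_2\ge r\lambda/4=\ell/4$, which contradicts the choice of $\ell$. Therefore $M\le C$.
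\end{proof}

The next lemma is stated for all $\kappa\in[0,1]$, as it will also be applied to limits of smooth solutions. It uses Campanato's theorem \cite{Ca1964}: if
\begin{equation}\label{camp}
\inf_{P\in\mathcal{P}}\|\psi-P\|_{L_2(B_\rho(x))}\le K\rho^{3+\alpha}\,,\qquad0<\rho\le\rho_0\,,
\end{equation}
for all $x$ in a disc, then $\psi$ is of class $C^{2,\alpha}$ on that disc, with a norm controlled by $K$, $\rho_0$, $\alpha$, and the $L_2$-norm of $\psi$. We also use the interpolation inequality
\begin{equation}\label{interp}
\|\nabla z\|_{L_\infty}\le C\|z\|_{L_2}^{\alpha/(2+\alpha)}\|z\|_{C^{1,\alpha}}^{2/(2+\alpha)}\,,
\end{equation}
which holds on discs and on $\T^2$.

\begin{lemma}\label{Lcont}
Let $\kappa\in[0,1]$ and $t_1<t_2<t_3<\infty$. Let $u$ be a divergence free solution to \eqref{pla} on $I:=(t_1,t_3)$ with zero mean. Assume that $Du$ is bounded, $\partial_tu\in L_\infty(I,L_2)$, and $\partial_tV\in L_2(I\times\T^2)$. Then $Du$ is uniformly continuous on $(t_2,t_3)\times\T^2$, and $\nabla u$ is locally H\"older continuous on the subset where $\kappa+|Du|>0$.
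\end{lemma}

\begin{proof}
Let $\lambda:=1+\|Du\|_{L_\infty(I\times\T^2)}$. By \eqref{alg2} and Korn's inequality, $\psi$ is a local solution and $g\in L_\infty(I,L_4)$. Let $\beta\in(0,1)$. By \eqref{scal2} and the absolute continuity of the integral of $|\partial_tV|^2$, there is $r>0$ such that Proposition~\ref{P1} applies to the $(r,\lambda)$-rescaling at every point of $(t_2,t_3)\times\T^2$. Thus the essential oscillation of $Du$ is at most $\beta\lambda$ on all cylinders of a fixed size. As $\beta$ is arbitrary, $Du$ has a uniformly continuous representative.

Near a point where $\kappa+|Du|>0$, we have $\kappa+|Du|\ge2\beta\lambda$ for some $\beta\in(0,1)$. Proposition~\ref{P1}~(b) then gives \eqref{camp} for $\psi(t)$, uniformly in $(t,x)$ near that point. Hence $u(t)$ is locally bounded in $C^{1,\alpha}$. H\"older continuity of $\nabla u$ in time follows from \eqref{interp} with $z=u(t)-u(s)$.
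\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
We claim that, for $m\ge3$, smooth solutions and their Fourier--Galerkin approximations satisfy
\begin{equation}\label{Hm}
\frac{\rd}{\rd t}\|\nabla^mu\|_2^2\le K\big(1+\|\nabla^mu\|_2^2\big)\,,\qquad t\le T\,,
\end{equation}
where $K$ depends only on $m$, $p$, $\kappa$, $f$, $T$, a bound for $G:=Du(t)$, and a modulus of continuity of $G$.

Let $X:=\|\nabla^mG\|_2$ and let $G_h$ be a mollification of $G$. For $1\le j<m$, the Gagliardo--Nirenberg inequality gives
\begin{equation*}
\|\nabla^jG\|_{2m/j}\le C\|G-G_h\|_\infty^{1-j/m}X^{j/m}+C(h)\|G\|_\infty\,.
\end{equation*}
The difference $\nabla^mS(G)-S'(G)\nabla^mG$ is bounded by a sum of products $K\prod_i|\nabla^{j_i}G|$ with $1\le j_i<m$ and $\sum_ij_i=m$. Choosing $h$ small and using the inequalities of H\"older and Young, we see that its $L_2$-norm is at most $\varepsilon X+K(\varepsilon)$ for any $\varepsilon>0$. Moreover, $S'(G)$ is uniformly positive definite, and $\|\nabla^m(u\otimes u)\|_2\le K\|\nabla^mu\|_2$. Applying $\nabla^m$ to \eqref{pla} and testing with $\nabla^mu$ gives \eqref{Hm}.

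Since $H^3\subset C^{1,1/2}$, \eqref{Hm} bounds the Galerkin approximations in every $H^m$ on a time interval determined by $\|u^{in}\|_{H^3}$. We thus obtain a smooth solution on a maximal interval $[0,T_*)$, and $\|u\|_{H^3}$ is unbounded on $[0,T_*)$ if $T_*<\infty$. Suppose that $T_*<\infty$. The bounds of Proposition~\ref{P2} do not depend on $T'<T_*$. By Lemma~\ref{Lcont}, $Du$ is then bounded and uniformly continuous on $[T_*/2,T_*)\times\T^2$. So \eqref{Hm} bounds $\|u\|_{H^3}$ up to $T_*$, a contradiction.
\end{proof}

\section{A uniform H\"older estimate: $p\ge2$}\label{sec4}

The radius $r$ in the proof of Lemma~\ref{Lcont} depends on the solution. For $p\ge2$, we now replace that argument by a quantitative one. Throughout this section, $p\ge2$ and $\kappa\in(0,1]$.

\begin{proposition}\label{P3}
There is $\alpha\in(0,1)$, depending only on $p$, such that the solution given by Theorem~\ref{Th2} satisfies
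\begin{equation*}
\|u(t)\|_{C^{1,\alpha}(\T^2)}\le C\,,\qquad0<\tau\le t\le T\,,
\end{equation*}
where $C$ depends only on $p$, $\tau$, $T$, $f$, and an upper bound for $\|u^{in}\|_{H^1}$.
\end{proposition}

Write $f=\dv F$ with $F$ smooth and periodic. After a rescaling \eqref{scal}, and dropping the tildes, the velocity $u=\nabla^\perp\psi$ solves
\begin{equation}\label{h1}
\partial_tu+\nabla\pi=\dv\big(S(Du)+N\big)\,,\qquad N:=F-\eta\,u\otimes u\,,
\end{equation}
with $\eta=r^2\lambda^{3-p}$, $f=\dv F$, and $g=\dv N$. The functions $\psi$ and $F$ are smooth and periodic in $x$, now with period $1/r$. Given $\mu\in(0,1]$, we call such a solution on $[-1,0]\times\R^2$ \emph{$\mu$-admissible} if
\begin{subequations}\label{adm}
\begin{gather}
\kappa+|Du|\le1\;\text{ in }\;Q_1\,,\qquad|S(Du)|\le2^p(1+|x|)^{1/2}\;\text{ in }\;[-1,0]\times\R^2\,,\label{adma}\\
[g]_{Q_1}+\sup_{t,\,x\ne y}\frac{|N(t,x)-N(t,y)|}{|x-y|^{1/2}}+\sup|\partial_tf|\le\mu\,,\qquad\eta\,(1+\sup|u|)\le1\,.\label{admb}
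\end{gather}
\end{subequations}
This property is preserved by $(r,1)$-rescalings at the origin with $r\le1$. In the next two lemmas, $C$ depends only on $p$.

\begin{lemma}\label{Lloc}
Let $u$ be $\mu$-admissible and let $A\in\mathbf{S}$ with $|A|\le1$. Then $\|\partial_tV\|_{L_2(Q_{1/4})}\le CY$, where
\begin{equation*}
Y:=\mu+\sup_{-1<t\le0}\Big(\|Du(t)-A\|_{L_2(B_1)}+\sum_{k\ge1}4^{-k}\|S(Du(t))-S(A)\|_{L_2(B_{2^k})}\Big)\,.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\zeta$ be $\partial_t\psi$ minus its mean over $B_1$, and let $\Sigma:=S(Du)-S(A)+N-N(t,0)$. The curl of \eqref{h1} reads $\Delta\zeta=\operatorname{curl}\dv\Sigma$. Let $\mathcal{T}:=\Delta^{-1}\operatorname{curl}\dv$. This operator is bounded on $L_2(\R^2)$, and away from the origin its kernel $\mathcal{K}$ is smooth and homogeneous of degree $-2$. Since $\zeta(t)$ and $\Sigma(t)$ are bounded, Liouville's theorem for harmonic functions shows that, up to a function of time,
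\begin{equation*}
\zeta(t,x)=\mathcal{T}\big(\mathbf{1}_{B_2}\Sigma(t)\big)(x)+\int_{|y|>2}\big(\mathcal{K}(x-y)-\mathcal{K}(-y)\big):\Sigma(t,y)\ \rd y\,,\qquad x\in B_1\,.
\end{equation*}
The difference of kernels is bounded by $C|y|^{-3}$. Using \eqref{admb} for the contribution of $N$, we obtain
\begin{equation}\label{h2}
\|\zeta(t)\|_{L_2(B_1)}\le C\sum_{k\ge1}4^{-k}\|\Sigma(t)\|_{L_2(B_{2^k})}\le CY\,,\qquad t\in(-1,0]\,.
\end{equation}

Next, let $\Phi_A:=\Phi(Du)-\Phi(A)-S(A):(Du-A)$. As $p\ge2$, we have $0\le\Phi_A\le C|Du-A|^2$ in $Q_1$. Let $\chi\in C_c^\infty(B_1)$ be a cut-off function with $\chi=1$ on $B_{1/2}$. We subtract $S(A)$ from the stress in \eqref{weak} and take $\varphi=\chi^2\zeta$. Since $(S(Du)-S(A)):\cD\zeta=\partial_t\Phi_A$ and $|\cD\varphi-\chi^2\cD\zeta|\le C(\chi|\nabla\zeta|+|\zeta|)$, Young's inequality and \eqref{h2} give
\begin{equation*}
\frac12\int\chi^2|\nabla\zeta|^2\ \rd x+\frac{\rd}{\rd t}\int\chi^2\Phi_A\ \rd x\le CY^2\,.
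\end{equation*}
Consequently,
\begin{equation}\label{h3}
\int_{-1}^0\|\zeta\|_{H^1(B_{1/2})}^2\ \rd t\le CY^2\,.
\end{equation}

Finally, we differentiate \eqref{weak} in time. With $w:=\partial_tu=\nabla^\perp\zeta$, this gives
\begin{equation*}
\int\left[\nabla\partial_t\zeta\cdot\nabla\varphi+\partial_tS(Du):\cD\varphi\right]\ \rd x=\int\left[\partial_tf\cdot\nabla^\perp\varphi+2\eta\,(u\otimes w):\cD\varphi\right]\ \rd x\,.
\end{equation*}
For $1/4\le\rho<\sigma\le1/2$, we use the test function that Lemma~\ref{LB1} associates with $\zeta$. The leading part of $\cD\varphi$ is $\chi^2Dw$. In $Q_1$, \eqref{alg} and $p\ge2$ give $\partial_tS(Du):Dw\simeq|\partial_tV|^2$ and $|\partial_tS(Du)|\le C|\partial_tV|$. Since $u$ and $w$ are divergence free,
\begin{equation*}
2\int\chi^2(u\otimes w):Dw\ \rd x=-\int\Big[\chi^2\,Du:(w\otimes w)+\Big((u\cdot w)w+\frac{|w|^2}{2}u\Big)\cdot\nabla\chi^2\Big]\ \rd x\,.
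\end{equation*}
With the notation of Lemma~\ref{LB1}, \eqref{adm} thus leads to
\begin{equation*}
\mathcal{H}'+c\|\partial_tV\|_{L_2(B_\rho)}^2\le\frac c2\|\partial_tV\|_{L_2(B_\sigma)}^2+C_*\big(\|\zeta\|_{H^1(B_\sigma)}^2+\mu^2\big)\,,
\end{equation*}
while $\mathcal{H}\le C_*\|\zeta\|_{H^1(B_\sigma)}^2$. We multiply by a function of time which increases linearly from $0$ at $-\sigma^2$ to $1$ at $-\rho^2$ and is constant afterwards, and we integrate. By \eqref{h3}, the function $X(\rho):=\|\partial_tV\|_{L_2(Q_\rho)}^2$ satisfies $X(\rho)\le X(\sigma)/2+C_*Y^2$. The conclusion follows from \eqref{iter}.
\end{proof}

\begin{lemma}\label{Lsmall}
Given $\delta>0$, there are $\mu_1,\rho_1\in(0,1)$, depending only on $p$ and $\delta$, such that $\|\partial_tV\|_{L_2(Q_{\rho_1})}\le\delta$ for every $\mu_1$-admissible solution.
\end{lemma}

\begin{proof}
Lemma~\ref{Lloc} with $A=0$ and \eqref{adma} give $\|\partial_tV\|_{L_2(Q_{1/4})}\le C$. Let $\sigma\in(0,1)$ and $n\ge1$. Among the radii $s=\sigma^i/4$, $0\le i<n$, there is one with $\|\partial_tV\|_{L_2(Q_s\setminus Q_{\sigma s})}\le Cn^{-1/2}$. For this radius, H\"older's inequality gives
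\begin{equation*}
s^{-2}\|\partial_tV\|_{L_1(Q_s)}\le C\big(n^{-1/2}+\sigma^2\big)\,.
\end{equation*}
Let $\varepsilon>0$. For suitable $\sigma$ and $n$, depending only on $p$ and $\varepsilon$, and for $\mu_1\le\delta_\varepsilon/2$, Lemma~\ref{Lflat} applies to the $(\rho,1)$-rescaling with $\rho:=s/R_\varepsilon$. It provides $A\in\mathbf{S}$ with $|A|\le1$ and
\begin{equation}\label{h4}
\|Du(t)-A\|_{L_2(B_\rho)}\le\varepsilon\rho\,,\qquad t\in[-\rho^2,0]\,.
\end{equation}
We now apply Lemma~\ref{Lloc} with this matrix to the $(2^{-m}\rho,1)$-rescaling, where $m\ge1$. The terms with $k\le m$ are estimated by \eqref{h4} and the Lipschitz continuity of $S$, and the others by \eqref{adma}. This gives
\begin{equation*}
\|\partial_tV\|_{L_2(Q_{2^{-m-2}\rho})}\le C\big(\mu_1+2^m\varepsilon+2^{-m/2}\big)\,.
\end{equation*}
We choose $m$, then $\varepsilon$, and then $\mu_1$ so that the right-hand side is at most $\delta$. The claim follows with $\rho_1:=2^{-m-4}\sigma^n/R_\varepsilon$.
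\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3}]
By Lemma~\ref{Lsmall} and Proposition~\ref{P1}~(b) with $\beta=1/4$, there are $\mu,\rho_*,\alpha_0\in(0,1)$, depending only on $p$, such that every $\mu$-admissible solution satisfies
\begin{equation}\label{alt}
\kappa+|Du|\le\frac12\;\text{ in }\;Q_{\rho_*}\qquad\text{or}\qquad\cE(r)\le Cr^{\alpha_0}\;\text{ for }\;r\in(0,1]\,.
\end{equation}
In the second alternative, the radii $r\ge\rho_*$ are covered by \eqref{proj}.

By Proposition~\ref{P2}, there is $\lambda_0\in[1,C]$ with $\kappa+|Du|\le\lambda_0$ on $[\tau/2,T]\times\T^2$. In particular, $u$ is bounded in $W_4^1\subset C^{1/2}$ on that time interval. Fix $(t_0,x_0)\in[\tau,T]\times\T^2$, and let $r_0\in(0,1/2)$ satisfy $r_0^2\le\tau/2$. We set
\begin{equation*}
\vartheta:=4^{-p}\rho_*\,,\quad r_j:=\vartheta^jr_0\,,\quad\lambda_j:=2^{-j}\lambda_0\,,\quad\mathcal{Q}_j:=\big(t_0-r_j^2\lambda_j^{2-p},t_0\big]\times B_{r_j}(x_0)\,,
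\end{equation*}
and denote the $(r_j,\lambda_j)$-rescaling at $(t_0,x_0)$ by $u_j$. In the variables of $u_j$, the cylinder $\mathcal{Q}_j$ becomes $Q_1$ and $\mathcal{Q}_{j+1}$ becomes a subset of $Q_{\rho_*}$.

Let $J$ be the largest integer such that $\kappa+|Du|\le\lambda_j$ in $\mathcal{Q}_j$ for all $j\le J$. It is finite because $\kappa>0$. We check that $u_J$ is $\mu$-admissible. For $i\ge1$, $\vartheta^{1-i}\le|x|<\vartheta^{-i}$, and $t\in[-1,0]$, the stress of $u_J$ is bounded by $2^{i(p-1)}\le2^{p-1}|x|^{1/2}$. This proves \eqref{adma}. Under \eqref{scal}, $N$ is multiplied by $\lambda^{1-p}$ and $\partial_tf$ by $r^3\lambda^{3-2p}$, while $\eta\tilde u=r\lambda^{2-p}u$. Since $r_J^{1/2}\lambda_J^{1-p}\le r_0^{1/2}$ and $\lambda_J\le C$, both left-hand sides in \eqref{admb} are at most $Cr_0^{1/2}$. So \eqref{admb} holds for a suitable $r_0\ge1/C$.

By the maximality of $J$, $u_J$ satisfies the second alternative in \eqref{alt}. Together with \eqref{proj}, this gives
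\begin{equation*}
\inf_{P\in\mathcal{P}}\rho^{-3}\|\psi(t_0)-P\|_{L_2(B_\rho(x_0))}\le
\begin{cases}
C\lambda_j\,,&r_{j+1}<\rho\le r_j\,,\quad j<J\,,\\
C\lambda_J(\rho/r_J)^{\alpha_0}\,,&0<\rho\le r_J\,.
\end{cases}
\end{equation*}
Let $\alpha\in(0,\alpha_0]$ satisfy $\vartheta^\alpha\ge1/2$. Then $\lambda_j\le Cr_j^\alpha$, and the right-hand side is at most $C\rho^\alpha$. This is \eqref{camp}, and Campanato's theorem completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{Th1}}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{Th1}]
\noindent\textsl{Existence and regularity}. Choose $\kappa_n\in(0,1]$ with $\kappa_n\to\kappa$, and let $u_n$ be the solution given by Theorem~\ref{Th2} for $\kappa_n$ and the mollification of $u^{in}$ at scale $1/n$. We write $S_n$ and $V_n$ for the corresponding nonlinearities, and we set $p':=p/(p-1)$.

By \eqref{e1}, $(u_n)$ is bounded in $L_\infty((0,T),H^1)$ and $(S_n(Du_n))$ is bounded in $L_{p'}((0,T)\times\T^2)$. Hence $(\partial_tu_n)$ is bounded in $L_{p'}((0,T),H^{-3})$. By the Arzel\`a--Ascoli theorem and interpolation, a subsequence converges to some $u$ in $C([0,T],L_2)$ for every $T>0$.

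By \eqref{e1} and \eqref{e2}, $(V_n(Du_n))$ is bounded in $H^1((\tau,T)\times\T^2)$ for all $0<\tau<T$. It thus converges a.e. along a further subsequence. In view of \eqref{alg} and \eqref{e3}, it follows that $Du_n\to Du$ a.e. Vitali's theorem then gives $S_n(Du_n)\to S(Du)$ in $L_1((0,T)\times\T^2)$. Therefore $u$ is a strong solution, and it inherits \eqref{e1}--\eqref{e3}.

Assertions (r1) and (r2) now follow from \eqref{e3} and Lemma~\ref{Lcont}. For $p\ge2$, the bound of Proposition~\ref{P3} also passes to the limit. Combined with \eqref{e2} and \eqref{interp}, it gives (r3), after decreasing $\alpha$.

\medskip

\noindent\textsl{Uniqueness}. We use Yudovich's argument \cite{Yu1963}. Let $u$ and $v$ be strong solutions with the same data, and put $z:=u-v$ and $y:=\|z\|_2^2$. By \eqref{strong}, $z\in L_p((0,T),W_p^1)\cap L_\infty((0,T),L_4)$. The stresses belong to $L_{p'}$ and the convective terms to $L_\infty((0,T),L_{4/3})$. After mollifying in space, we may therefore test the difference of the equations with $z$. By the monotonicity of $S$, for $q>2$,
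\begin{equation*}
y'\le2\int_{\T^2}|Du||z|^2\ \rd x\le2\|Du\|_q\,\|z\|_4^{4/q}\,y^{1-2/q}\,.
\end{equation*}
The Sobolev inequality $\|\cdot\|_s\le C\sqrt s\,\|\cdot\|_{H^1}$ gives $\|Du\|_q\le Cq^{1/p}\big(1+\|V(Du)\|_{H^1}^2\big)$ for $q\ge p$. Integrating, we find $y\le(Cq^{1/p-1})^{q/2}$ on $[0,T]$, with $C$ independent of $q$. Letting $q\to\infty$ gives $y=0$.
\end{proof}

\appendix

\section{A Liouville theorem for steady flows}\label{appA}

The following result was used in the proof of Lemma~\ref{Lflat}. It is related to the decay estimates of \cite{DKS2014}, and we give a short direct proof.

\begin{lemma}\label{LA}
Let $p\in(1,\infty)$, $\kappa\in[0,1]$, and $\psi\in H^2_{loc}(\R^2)$. Assume that $G:=\cD\psi$ satisfies $|G|\le1$ and $\int S(G):\cD\varphi\ \rd x=0$ for all compactly supported $\varphi\in H^2(\R^2)$. Then $G$ is constant.
\end{lemma}

\begin{proof}
Fix $h\in B_1$ and set
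\begin{equation*}
z:=\psi(\cdot+h)-\psi\,,\qquad\Sigma:=S(G(\cdot+h))-S(G)\,,\qquad I(\rho):=\int_{B_\rho}\Sigma:\cD z\ \rd x\,.
\end{equation*}
The integrand is non-negative and $I(\rho)\le C\rho^2$. We claim that
\begin{equation}\label{A1}
I(\rho)^2\le C\big(I(2\rho)-I(\rho)\big)\,,\qquad\rho\ge1\,.
\end{equation}
Let $0\le\chi\in C_c^\infty(B_{2\rho})$ satisfy $\chi=1$ on $B_\rho$ and $|\nabla^k\chi|\le C\rho^{-k}$ for $k\le3$. For $\nu\in\mathcal{N}$, the field $Z:=\cD(\chi(z-\nu))-\chi\cD z$ belongs to $H^1(\R^2)$ and vanishes outside $U:=B_{2\rho}\setminus B_\rho$. The test function $\chi(z-\nu)$ gives $I(\rho)\le-\int\Sigma:Z\ \rd x$.

Let first $p\ge2$. By \eqref{korn} and scaling, there is $\nu_0\in\mathcal{N}$ with $\|\nabla^k(\psi-\nu_0)\|_{L_2(B_{3\rho})}\le C\rho^{3-k}$ for $k=1,2$. The choice $\nu:=\nu_0(\cdot+h)-\nu_0$ then gives $\|Z\|_{L_2}\le C$. Since $|\Sigma|^2\le C\,\Sigma:\cD z$ by \eqref{alg}, \eqref{A1} follows.

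Let now $p<2$. By \eqref{korn} on $U$, we can choose $\nu$ such that $\|\nabla Z\|_{L_2}\le C\rho^{-1}\|\cD z\|_{L_2(U)}$. Moving the difference onto $Z$, we obtain
\begin{equation*}
\Big|\int\Sigma:Z\ \rd x\Big|=\Big|\int S(G):\big(Z(\cdot-h)-Z\big)\ \rd x\Big|\le C\|\nabla Z\|_{L_1}\le C\|\cD z\|_{L_2(U)}\,.
\end{equation*}
Since $|\cD z|^2\le C\,\Sigma:\cD z$ by \eqref{alg}, \eqref{A1} follows again.

If $I(\rho)>0$ for some $\rho\ge1$, then \eqref{A1} forces first $I(2^k\rho)\to\infty$ and then $I(2^{k+1}\rho)/I(2^k\rho)\to\infty$. This contradicts the quadratic bound on $I$. Hence $G(\cdot+h)=G$ for all $h\in B_1$.
\end{proof}

\section{A Caccioppoli inequality without pressure}\label{appB}

In this appendix, $1/4\le\rho<\sigma\le1$, and $C_*$ stands for constants of the form $C(\sigma-\rho)^{-k}$ with a universal $k$. We fix $\chi\in C_c^\infty(B_\sigma,[0,1])$ with $\chi=1$ on $B_\rho$ and $\|\chi\|_{C^2}\le C_*$. We also recall \cite[Lemma~6.1]{Gi2003}. If $X\ge0$ is bounded on $[r,2r]$, with $r\in\{1/4,1/2\}$, and $K\ge0$, then
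\begin{equation}\label{iter}
X(\rho)\le\frac12X(\sigma)+C_*K\;\text{ for all }\;r\le\rho<\sigma\le2r\quad\Longrightarrow\quad X(r)\le CK\,.
\end{equation}
We begin with a test function which turns the time derivative in \eqref{weak} into an exact derivative.

\begin{lemma}\label{LB1}
Let $\phi\in H^1(I,H^1(B_\sigma))\cap L_2(I,H^2(B_\sigma))$. There are functions $\varphi(t)\in H_0^2(B_\sigma)$ and an absolutely continuous $\mathcal{H}\ge0$ such that, for a.a. $t\in I$,
\begin{gather*}
\int\nabla\partial_t\phi\cdot\nabla\varphi\ \rd x=\frac12\mathcal{H}'\,,\qquad\|\phi\|_{H^1(B_\rho)}\le\mathcal{H}^{1/2}+C_*\|\phi\|_{L_2(B_\sigma)}\,,\\
\|\cD\varphi-\chi^2\cD\phi\|_{L_2}+\|\varphi\|_{H^1}+\mathcal{H}^{1/2}\le C_*\|\phi\|_{H^1(B_\sigma)}\,.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\mathcal{J}:=(1-\Delta)^{-1}$ on $\R^2$. We set $v:=-\mathcal{J}(\chi\Delta\phi)$, $\varphi:=\chi v$, and $\mathcal{H}:=\|v\|_{H^1(\R^2)}^2$. Then
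\begin{equation*}
\int\nabla\partial_t\phi\cdot\nabla\varphi\ \rd x=-\langle\chi\Delta\partial_t\phi,v\rangle=\langle(1-\Delta)\partial_tv,v\rangle=\frac12\mathcal{H}'\,.
\end{equation*}
Moreover, $v=\chi\phi-\mathcal{J}h$ with $h:=\chi\phi-2\nabla\chi\cdot\nabla\phi-\phi\Delta\chi$. The stated bounds follow from
\begin{equation*}
\|\mathcal{J}h\|_{H^2}\le C\|h\|_{L_2}\le C_*\|\phi\|_{H^1(B_\sigma)}\,,\qquad\|\mathcal{J}h\|_{H^1}=\|h\|_{H^{-1}}\le C_*\|\phi\|_{L_2(B_\sigma)}\,.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{LB2}
Let $I=(-1,0)$, $\phi\in H^1(I,H^1(B_1))\cap L_2(I,H^2(B_1))$, $g\in L_2(Q_1)$, and $\Lambda\ge1$. Let $\Sigma$ be a matrix field with $|\Sigma|\le\Lambda|\cD\phi|$ and $\Sigma:\cD\phi\ge\Lambda^{-1}|\cD\phi|^2$. Assume that, for a.a. $t\in I$,
\begin{equation}\label{B2}
\int\left[\nabla\partial_t\phi\cdot\nabla\varphi+\Sigma:\cD\varphi-g\cdot\nabla^\perp\varphi\right]\ \rd x=0\quad\text{for all $\varphi\in H_0^2(B_1)$ with zero mean.}
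\end{equation}
Then
\begin{equation*}
\sup_{-1/4<t\le0}\|\phi\|_{H^1(B_{1/2})}^2+\|\cD\phi\|_{L_2(Q_{1/2})}^2\le C(\Lambda)K\,,\qquad K:=\sup_I\|\phi\|_{L_2(B_1)}^2+\|g\|_{L_2(Q_1)}^2\,.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $\chi_0\in C_c^\infty(B_{1/2})$ with integral one. Subtracting $\frac14|x|^2\int\phi\Delta\chi_0\ \rd x$ from $\phi$ changes neither $\cD\phi$ nor \eqref{B2}, and this correction is bounded in $H^1(B_1)$ by $CK^{1/2}$. We may thus assume that $\int\nabla\phi\cdot\nabla\chi_0\ \rd x=0$ at all times.

Let $1/2\le\rho<\sigma\le1$ and let $\varphi$ be given by Lemma~\ref{LB1}. We use $\varphi-\chi_0\int\varphi\ \rd x$ in \eqref{B2}. By our normalization, the correction does not contribute to the first term. Hence
\begin{equation*}
\frac12\mathcal{H}'+\Lambda^{-1}\|\cD\phi\|_{L_2(B_\rho)}^2\le C_*\big(\|\phi\|_{H^2(B_\sigma)}+\|g\|_{L_2(B_1)}\big)\|\phi\|_{H^1(B_\sigma)}\,.
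\end{equation*}
We multiply by a Lipschitz cut-off in time which vanishes at $-\sigma^2$ and equals one on $[-\rho^2,0]$, and we integrate. We then use Korn's inequality on $B_\rho$, the interpolation inequality $\|\phi\|_{H^1}^2\le C\|\phi\|_{H^2}\|\phi\|_{L_2}$ on $B_\sigma$, and Young's inequality. This gives
\begin{equation*}
\sup_{-\rho^2<t\le0}\mathcal{H}+X(\rho)\le\frac12X(\sigma)+C_*K\,,\qquad X(\rho):=\int_{-\rho^2}^0\|\phi\|_{H^2(B_\rho)}^2\ \rd t\,.
\end{equation*}
By Lemma~\ref{LB1}, the function $\rho\mapsto X(\rho)+\frac12\sup_{-\rho^2<t\le0}\|\phi\|_{H^1(B_\rho)}^2$ therefore satisfies the hypothesis of \eqref{iter} with $r=1/2$, and the claim follows.
\end{proof}

\end{document}
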